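# The Exact Approximability of Multi-Agent Contracts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best possible approximation ratio for the multi-agent contract problem in its two central cases. For submodular rewards with value queries it is $1/(1-\Omega)=2.3102\ldots$, where $\Omega e^{\Omega}=1$. For XOS rewards with value and demand queries it is $1+z^2/(4(z-1))=2.2277\ldots$, where $z>1$ solves $z-1=2\ln z$. For XOS or subadditive rewards with value queries alone, it is $n^{2/3}$ up to a logarithmic factor. For multi-project contracts, our methods give ratios $4$ (XOS) and $14/3+\varepsilon$ (submodular), in place of constants above $5000$.

## 1. Introduction

A principal chooses a team from a set $N$ of $n$ agents. Agent $i$ has effort cost $c_i\ge0$. A team $S$ yields expected reward $f(S)$, where $f$ is monotone and $f(\emptyset)=0$.

Write $m_i(S)=f(S)-f(S-i)$. Effort is hidden, so agent $i\in S$ works only if promised a share $c_i/m_i(S)$ of the reward. The total share and the principal's revenue are
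$$p(S)=\sum_{i\in S}\frac{c_i}{m_i(S)},\qquad g(S)=(1-p(S))f(S).$$
Here $0/0=0$, and $g(S)=-\infty$ if $p(S)=\infty$. The goal is to approximate $\mathrm{OPT}=\max_S g(S)$. The model is due to Babaioff, Feldman and Nisan [2] and Dütting, Ezra, Feldman and Kesselheim [5].

A *value query* returns $f(S)$. A *demand query* at prices $q\ge0$ returns a maximizer of $f(S)-q(S)$, where $q(S)=\sum_{i\in S}q_i$. A function is *XOS* if it is a maximum of nonnegative additive functions. Monotone submodular functions are XOS, and XOS functions are subadditive.

In the *multi-project* problem of Alon, Castiglioni, Chen, Ezra, Li and Talgam-Cohen [1], each project $j$ has its own reward $f_j$ and costs $c_{ij}$. The principal chooses disjoint teams to maximize total revenue.

### Previous and new bounds

| Setting | Previous upper bound | Previous lower bound | This paper |
|---|---|---|---|
| Submodular, value queries | $6.128$ [10] | $1.42$ [7] | **exactly $2.3102\ldots$** |
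| XOS, value and demand queries | $258$ [5]; $3.287$ if submodular [10] | $1.136$ [5] | **exactly $2.2277\ldots$** |
| XOS or subadditive, value queries | $O(n)$ [5] | order $n^{1/6}$ [7] | $\tilde\Theta(n^{2/3})$ |
| Multi-project XOS, both queries | above $5000$ [1] | inherited from one project | $4$ |
| Multi-project submodular, value queries | above $5000$ [1] | inherited from one project | $14/3+\varepsilon$ |

The multi-project problem also contains welfare maximization, as the case of zero costs. For one project with subadditive rewards and demand queries, the answer $\Theta(\sqrt n)$ is known [5, 6].

Throughout, $\Omega=0.567143\ldots$ is the solution of $\Omega e^\Omega=1$. Let $z=3.512862\ldots$ be the root above $1$ of $z-1=2\ln z$, and put
$$s=\frac{z}{\sqrt{z-1}}=2.21603\ldots,\qquad \rho=1+\frac{s^2}{4}=2.22770\ldots$$
In the following theorems, $\varepsilon>0$ is any small constant.

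**Theorem 1.** For submodular rewards there is a deterministic polynomial-time $(\frac1{1-\Omega}+\varepsilon)$-approximation using value queries. Ratio $\frac1{1-\Omega}-\varepsilon$ requires exponentially many value queries, even with randomization. It is also NP-hard to achieve for explicitly given coverage functions.

**Theorem 2.** For XOS rewards there is a deterministic polynomial-time $(\rho+\varepsilon)$-approximation using value and demand queries. Ratio $\rho-\varepsilon$ requires exponentially many such queries, even with randomization.

**Theorem 3.** For subadditive rewards there is a deterministic polynomial-time $O(n^{2/3})$-approximation using value queries. No randomized algorithm with polynomially many value queries has ratio $o((n/\log n)^{2/3})$, even for XOS rewards.

**Theorem 4.** The multi-project problem has a randomized polynomial-time $4$-approximation for XOS rewards, using value and demand queries. It has a deterministic polynomial-time $(14/3+\varepsilon)$-approximation for submodular rewards, using value queries.

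Since $\rho<1/(1-\Omega)$, demand queries provably help for submodular rewards.

### Where the constants come from

Following [5], give agent $i$ the *weight* $w_i=\sqrt{c_i}$.

In the submodular case, a greedy team with $y$ times the optimal weight collects a fraction $1-e^{-y}$ of the optimal reward. Its marginals have decayed by a factor $e^{-y}$, so it needs $ye^y$ times the optimal share. The two shares agree at $y=\Omega$.

In the XOS case, suppose weights are small and no team we can find earns more than $1$. Then the (weight, reward) pairs we can find lie below a convex curve $H$. Demand queries see only its concave envelope $1+sx$. A team of weight $x$ hidden under that envelope earns up to $1+sx-x^2$, whose maximum is $\rho$.

Much of the work in both algorithms is showing that agents of large weight cause no further loss.

**Borrowed ideas.** Square-root prices and inequalities (1)–(2) below come from [5], and our peeling procedure resembles the scaling procedure there. Guessing a few large elements is standard for submodular knapsack problems [12]. Our query lower bounds use hidden sets, in the spirit of [3, 5, 7, 11]. Our NP-hardness proof uses Feige's coverage construction [8], first applied to contracts in [7]. Section 7 retains the matching step and the configuration LP approach of [1].

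## 2. Preliminaries

Multiplying $f$ and all costs by a common factor preserves $p$ and scales $g$. We therefore do not require $f\le1$. We describe algorithms in real arithmetic; their guarantees leave slack for rounding to polynomially many bits.

Let $f$ be XOS and $A\subseteq S$. Choose an additive $a\le f$ with $a(S)=f(S)$. Then $m_i(S)\le a_i$, so
$$\sum_{i\in A}m_i(S)\le f(A).\tag{1}$$
If $p(S)<\infty$, Cauchy–Schwarz gives
$$w(A)^2\le\Big(\sum_{i\in A}\frac{c_i}{m_i(S)}\Big)\Big(\sum_{i\in A}m_i(S)\Big).\tag{2}$$
Taking $A=S$, we get
$$g(S)\le U(S):=f(S)-w(S)^2.\tag{3}$$

Let $M=\max\{0,\max_i(f(\{i\})-c_i)\}$. For subadditive $f$, both $g(S)$ and $U(S)$ are at most $f(S)-c(S)\le |S|M$. Hence $M\le\mathrm{OPT}\le nM$, and we may assume $M>0$.

**Peeling.** To *peel* a set $S$, repeatedly delete a positive-weight agent minimizing $m_i/w_i$, with marginals taken in the current set. Stop when no positive-weight agent remains. This produces a chain of sets starting at $S$. Return the one with the highest revenue, and call that revenue $R(S)\ge0$.

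**Lemma 5.** For every monotone $f$, we have $R(S)\ge f(S)-w(S)\sqrt{f(S)}$. Consequently,
$$f(S)\le2R(S)+w(S)^2\qquad\text{and}\qquad R(S)\ge\tfrac34f(S)-w(S)^2.\tag{4}$$

*Proof.* Assume $\lambda=\sqrt{f(S)}>0$. Let $S'$ be the first set in the chain in which every agent has $m_i\ge\lambda w_i$. Every earlier deletion increases $f-\lambda w$. Also $p(S')\le w(S')/\lambda$ and $f(S')\le\lambda^2$. Therefore
$$g(S')\ge f(S')-\lambda w(S')\ge f(S)-\lambda w(S).$$
Both parts of (4) follow by AM–GM. ∎

## 3. The algorithm for submodular rewards

Put $r=1-\Omega=0.432856\ldots$. We prove a stronger statement, which also handles a budget on payments.

**Proposition 6.** Let $f$ be submodular, $B>0$ and $0<\delta\le1/10$. In time $n^{O(1/\delta)}$, using value queries, one can find $S$ with $p(S)\le B$ and
$$f(S)\ge(r-O(\delta))\max\{f(S^*):p(S^*)\le B\}.$$

To obtain the algorithm of Theorem 1, let $S^*$ maximize revenue and try the budgets $B_j=1-(1-\delta)^j$ for $j\ge1$. The first $B_j\ge p(S^*)$ satisfies $1-B_j\ge(1-\delta)(1-p(S^*))$, so it yields revenue $(r-O(\delta))\mathrm{OPT}$. Since $1-p(S^*)\ge M/f(N)$, polynomially many budgets suffice.

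We need one scalar inequality.

**Lemma 7.** Let $0\le\mu<r$ and $0\le\alpha\le1$, and put $D=(\Omega-\sqrt{r\alpha\mu})/(1-\mu)$. Then $0<D<1$ and $(1-\alpha)\ln(1/D)\le D$.

*Proof.* The bounds on $D$ follow from $\sqrt{r\alpha\mu}<r<\Omega<1-\mu$. If $D\ge\Omega$, then $\ln(1/D)\le\Omega\le D$ and we are done.

Otherwise put $d=\Omega-D>0$. Then $\mu>0$ and
$$\alpha=\frac{(d+D\mu)^2}{r\mu}.$$
We must show that $\alpha\ge1-D/\ln(1/D)$.

Suppose $d\le1/5$. AM–GM gives $\alpha\ge4dD/r$. Also $\ln(1/D)\le\Omega+d/D=(\Omega^2+rd)/D$, so
$$1-\frac D{\ln(1/D)}\le\frac{d(1+\Omega-d)}{\Omega^2+rd}.$$
It thus suffices that $4(\Omega-d)(\Omega^2+rd)-r(1+\Omega-d)\ge0$. This expression is concave in $d$. It exceeds $0.05$ at $d=0$ and exceeds $0.007$ at $d=1/5$.

Suppose $d>1/5$. Then $d/D>r$, so $(d+D\mu)^2/\mu$ is decreasing in $\mu$ on $(0,r]$. Hence $\alpha\ge(d+Dr)^2/r^2=(\Omega/r)^2(1-D)^2$. Using $\ln(1/D)\le1/(eD)$ and Cauchy–Schwarz,
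$$\alpha+\frac D{\ln(1/D)}\ge\frac{\Omega^2}{r^2}(1-D)^2+eD^2\ge\frac1{r^2/\Omega^2+1/e}>1.05.\qquad∎$$

### Proof of Proposition 6

Divide all costs by $B$, so that the budget is $1$. Let $S^*$ attain the maximum. The algorithm tries all the guesses below, abandons a guess if a step cannot be carried out, and returns the best feasible set it produces. We analyze the correct guess.

**Guessing.** For some $i$, the value $f(S^*)$ lies between $f(\{i\})$ and $nf(\{i\})$. So we can guess a scaling for which $1\le f(S^*)\le1+\delta$. By (1) and (2), $w(S^*)^2\le1+\delta$.

Call an agent *light* if $w_i\le\delta$. Guess the set $L$ of non-light agents of $S^*$. It has at most $2/\delta$ members. Put $\mu=f(L)$ and $\ell=w(L)$. Submodularity gives $p(L)\le1$, so if $\mu\ge r$ we return $L$. Assume from now on that $\mu<r$.

Put $\alpha=\ell^2/\mu$, with $\alpha=0$ if $L=\emptyset$. By (1) and (2), the members of $L$ receive total share at least $\alpha$ in $S^*$. Thus $\alpha\le1$, and $T^*=S^*\setminus L$ receives at most $1-\alpha$. By submodularity, the marginals of $T^*$ in $S^*$ sum to at most $f(S^*)-\mu$. So (2) gives
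$$w(T^*)^2\le(1-\alpha)(1-\mu)+\delta.$$

For light agents put $u_i=w_i+\delta/n$. Define
$$\tau=\sqrt{(1-\alpha)(1-\mu)+4\delta},\quad \sigma=\sqrt r,\quad \Delta=\Omega-\sigma\ell,\quad D=\frac\Delta{1-\mu},\quad\lambda=\frac\Delta\tau.$$
Then $u(T^*)\le\tau$, $\ell<\sigma$ and $\Delta>\Omega-r>0.13$. The number $D$ is the one in Lemma 7.

**Step 1: build a light team.** Write $F(T)=f(L\cup T)$. Start with $T=\emptyset$ and repeat the following.

- If some $i\in T$ has $F(T)-F(T-i)<(1-\delta)\lambda u_i$, delete it.
- Otherwise, if $F(T)<1-\Delta$, add a light $i\notin T$ with $F(T+i)-F(T)\ge(1-F(T))u_i/\tau$.
- Otherwise, stop.

An agent to add exists, because the marginal gains of the agents in $T^*\setminus T$ sum to at least $1-F(T)$, while $u(T^*)\le\tau$.

Consider the potential $\varphi(F(T))-u(T)$, where
$$\varphi(y)=\int_\mu^y\frac{\tau\,dt}{\max\{1-t,\Delta\}}.$$
The potential starts at $0$. Since $\varphi$ is convex, additions do not decrease it. Since $\varphi'\le1/\lambda$, each deletion increases it by at least $\delta u_i\ge\delta^2/n$.

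Just before any addition, $\varphi(F(T))\le\varphi(1-\Delta)=\tau\ln(1/D)=O(1)$. Hence the process stops after $O(n/\delta^2)$ steps. The potential is nonnegative just before the last addition, so the final set satisfies
$$u(T)\le\tau\ln(1/D)+2\delta.$$
It also satisfies $f(L\cup T)\ge1-\Delta=r+\sigma\ell$.

Put $\pi_i=u_i/((1-\delta)\lambda)=O(\delta)$. By submodularity, an agent $i\in T$ needs share at most $\pi_i$ in any subset of $L\cup T$ containing it. By Lemma 7,
$$\pi(T)\le\frac{\tau^2\ln(1/D)+2\delta\tau}{(1-\delta)\Delta}=\frac{(1-\alpha)\ln(1/D)}D+O(\delta)\le1+O(\delta).\tag{5}$$

**Step 2: prune the guessed agents.** Start with $A=L$. While some $i\in A$ has $m_i(A\cup T)<\sigma w_i$, delete it. At the end,
$$f(A\cup T)\ge r+\sigma w(A),\qquad f(A)\ge\sigma w(A),\tag{6}$$
where the second inequality uses (1). In any set between $A$ and $A\cup T$, the members of $A$ need total share at most $w(A)/\sigma$. Put $b=1-w(A)/\sigma\in(0,1]$.

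**Step 3: meet the budget.** Start with $T'=T$. While $\pi(T')>b$, delete an agent $i\in T'$ minimizing $m_i(A\cup T')/\pi_i$. Return $A\cup T'$. Its total share is at most $1$.

The marginals of the agents in $T'$ sum to at most $f(A\cup T')-f(A)$. So deleting $i$ loses at most a fraction $\pi_i/\pi(T')$ of this difference. Overall, at least a fraction $\theta=\pi(T')/\pi(T)$ of the initial difference survives.

Either $\theta=1$, or $\pi(T')\ge b-O(\delta)$. In both cases, (5) gives $\theta\ge b-O(\delta)$. By (6) and $\sigma^2=r$,
$$f(A\cup T')\ge\theta f(A\cup T)+(1-\theta)f(A)\ge\sigma w(A)+\theta r\ge r-O(\delta).\qquad∎$$

## 4. The algorithm for XOS rewards

### Two curves

For $x\ge0$, let $\gamma(x)=(x+\sqrt{x^2+4})/2$ and $G(x)=\gamma(x)^2$. Then
$$x=\gamma-1/\gamma,\qquad G=1+x\gamma=x^2+2-1/G.$$
By Lemma 5,
$$R(S)\le1\ \Longrightarrow\ f(S)\le G(w(S)).\tag{7}$$

For light agents there is a sharper bound. Let $\psi(y)=y-1-\ln y$ for $y\ge1$, and $\psi(y)=0$ for $y\le1$. This function is convex. Put $x_1=\sqrt{z-1}=1.5852\ldots$, and define $H(x)\ge1$ by
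$$\psi(H(x))=x^2/2\quad(0\le x\le x_1),\qquad H(x)=sx\quad(x\ge x_1).$$
Both definitions give $H(x_1)=z$. On $(0,x_1]$,
$$H'=\frac{xH}{H-1},\qquad H''=\frac H{H-1}\Big(1-\frac{x^2}{(H-1)^2}\Big)\ge0,\tag{8}$$
because $\psi(y)\le(y-1)^2/2$. Also $H'(x_1)=s$. Thus $H$ is increasing and convex, and $H(x)-sx$ is nonnegative, nonincreasing and convex.

Since $\psi(1.55)>0.1117>0.47^2/2$, we have $H(0.47)-0.47s<0.51$. By convexity,
$$H(x)-sx\le\min\{0.51,\ 0.46\max(x_1-x,0)\}\qquad\text{for }x\ge0.47.\tag{9}$$

**Lemma 8.** Let $f$ be XOS. Suppose $R(T)\le1$ and all weights in $T$ are at most $\delta\le1/10$. Then, with $x=w(T)$,
$$f(T)\le H(x)+4\delta x+3\delta.$$

*Proof.* We first show that every set $S$ in the peeling chain of $T$ satisfies
$$\psi(f(S))\le\tfrac12\big(w(S)^2+c(S)\big).\tag{10}$$
We induct from the end of the chain. The claim is trivial if $f(S)\le1$. This covers the last set, where $g=f$.

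If $f(S)>1$, then $g(S)\le1$ gives $p(S)\ge1-1/f(S)=\psi'(f(S))$. The next deleted agent $i$ minimizes $m_i/w_i$, so $m_i(S)\,p(S)\le w_iw(S)$. By convexity,
$$\psi(f(S))-\psi(f(S-i))\le m_i(S)\,\psi'(f(S))\le w_iw(S).$$
The right side of (10) drops by exactly $w_iw(S)$ when $i$ is deleted. This proves (10).

Since $c(S)\le\delta w(S)$, it follows that $f(S)\le H(w(S)+\delta)$ whenever $w(S)\le x_1-\delta$. If $x\le x_1-\delta$, this gives $f(T)\le H(x)+s\delta$, as required.

Otherwise let $S$ be the first set in the chain with $w(S)\le x_1-\delta$. Then $w(S)>x_1-2\delta$ and $f(S)\le z$. By (1), each deleted agent has ratio $m_i/w_i$ at most the current $f/w$, so $f/w$ does not decrease along the chain. Therefore
$$f(T)\le\frac{zx}{x_1-2\delta}\le(s+4\delta)x\le H(x)+4\delta x.\qquad∎$$

### The algorithm

Fix $\delta\le1/100$. Using $M\le\mathrm{OPT}\le nM$, guess a scaling for which
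$$\rho+24\delta\le\mathrm{OPT}\le\rho+25\delta<3.$$
It suffices to find a team with revenue above $1$.

Let $S^*$ be optimal, and again call an agent light if $w_i\le\delta$. Let $L$ be the set of non-light members of $S^*$. Put $\ell=w(L)$ and $\tau=w(S^*\setminus L)$.

For any partition $S^*=A\cup B$, inequalities (3) and (4) give
$$\mathrm{OPT}+(w(A)+w(B))^2\le f(A)+f(B)\le4\,\mathrm{OPT}+w(A)^2+w(B)^2.$$
Hence $w(A)w(B)\le9/2$. Splitting $L$ evenly by cardinality shows that $|L|\le5/\delta$. Splitting the light agents evenly by weight, up to $\delta$, shows that $\tau\le5$.

The algorithm guesses $L$ and sets $\lambda=\max\{s,2\ell\}$. It then makes one demand query, with these prices:

- $0$ on $L$;
- $(\lambda+4\delta)w_i$ on each light agent $i$;
- more than $f(N)$ on all other agents.

Let $T$ be the light part of the answer. The algorithm peels $L$, $T$ and $L\cup T$, and returns the best team found over all guesses.

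### Analysis

Suppose that, for the correct guess, all three peelings give revenue at most $1$. Put $x=w(T)$ and $F=f(L\cup T)-4\delta x-3\delta$. By (7), subadditivity and Lemma 8,
$$F\le G(\ell+x),\qquad F\le G(\ell)+H(x).\tag{11}$$
The demanded set is at least as good as $S^*$ at the chosen prices. Together with (3) and $\tau\le5$, this gives
$$F>\rho+(\ell+\tau)^2-\lambda\tau+\lambda x.\tag{12}$$

**Case 1: $\ell\le s/2$.** Here $\lambda=s$. Since $(\ell+\tau)^2\ge s(\ell+\tau)-s^2/4$, inequality (12) gives $F>1+s(\ell+x)$.

The first bound in (11) then forces $\gamma(\ell+x)>s$. So $\ell+x>s-1/s>1.76$. In particular, $x>0.47$ and $x_1-x<\ell$. By (9), $H(x)\le sx+0.46\ell$.

Also $G(\ell)\le1+\gamma(s/2)\ell\le1+1.7\ell$. The second bound in (11) now gives
$$F\le1+sx+2.16\ell\le1+s(\ell+x),$$
a contradiction.

**Case 2: $\ell>s/2$.** Here $\lambda=2\ell$, and (12) gives $F>\rho+\ell^2+2\ell x$.

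Since $G(\ell+x)<(\ell+x)^2+2$, the first bound in (11) forces $x^2>\rho-2$. So $x>0.47$. The second bound in (11), with (9) and $G(\ell)=\ell^2+2-1/G(\ell)$, yields
$$0.47(2\ell-s)+\frac1{G(\ell)}<2.51-\rho<0.29.$$
At $\ell=s/2$ the left side exceeds $1/1.7^2>0.34$. Its derivative in $\ell$ is $0.94-2/(\gamma^3+\gamma)$, which is positive because $\gamma(\ell)>1.69$. This is again a contradiction.

The algorithm therefore has ratio at most $\rho+25\delta$, and it runs in time $n^{O(1/\delta)}$. ∎

## 5. Matching lower bounds

### 5.1 Hiding a team

Each query lower bound uses a function $h$ that depends only on $|S|$, and functions $f_A\ge h$ indexed by a uniformly random $k$-set $A\subseteq N$. Costs do not depend on $A$. Demand oracles break ties by a fixed order on sets.

**Lemma 9.** Suppose each fixed query has different answers under $f_A$ and $h$ with probability at most $\beta$. Then an algorithm making $Q$ queries to $f_A$ earns more than the optimal revenue of $h$ with probability at most $(Q+1)\beta$.

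*Proof.* Fix the algorithm's random bits and run it on $h$. Treat its output $S$ as one more value query. With probability at least $1-(Q+1)\beta$, all answers agree with $f_A$. The algorithm then also outputs $S$ on $f_A$, and $f_A(S)=h(S)$. Since $f_A\ge h$, the marginals in $S$ are no larger under $f_A$ than under $h$. So its revenue is no larger either. ∎

We also use a sampling bound. If $n\ge4^{1/\eta}K$, a union bound shows that every fixed set $C$ of size at most $K$ satisfies
$$\Pr[\,|C\cap A|>\eta k\,]\le2^k(K/n)^{\eta k}\le2^{-k}.\tag{13}$$
Below, $\eta\le1/100$ is a small constant, $k$ is large, $K=\Theta(k)$ and $n=\lceil4^{1/\eta}K\rceil$. Thus $2^{-k}$ is exponentially small in $n$.

### 5.2 Submodular rewards: value queries

Give every agent cost $\Omega^2/k^2$. Define
$$\chi(x)=e^{-x}\quad(0\le x\le\eta),\qquad\chi(x)=e^{-\eta}(1+\eta-x)\quad(\eta\le x\le1).$$
This function is positive, decreasing, convex and at most $e^{-x}$. Put $\kappa=1-\eta e^{-\eta}$ and
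$$h(S)=\min\{\kappa,\,1-e^{-|S|/k}\},\qquad f_A(S)=\min\{\kappa,\,1-e^{-|S\setminus A|/k}\chi(|S\cap A|/k)\}.$$
Before truncation at $\kappa$, all marginals of $f_A$ are nonnegative and nonincreasing. Truncation preserves this, so $f_A$ is monotone and submodular.

We have $f_A\ge h$. Equality holds if $|S\cap A|\le\eta k$, and also if $|S|\ge K:=\lceil k(\eta+\ln(1/\eta))\rceil$. By (13), Lemma 9 applies with $\beta=2^{-k}$.

Under $f_A$, the team $A$ has reward $\kappa$ and marginals $e^{-\eta}/k$. Its revenue is $\kappa(1-e^\eta\Omega^2)$, which tends to $1-\Omega^2$ as $\eta\to0$.

Under $h$, a team of size $yk$ has marginals at most $e^{1/k-y}/k$. Its share is therefore at least $e^{-1/k}\Omega^2ye^y$. So the optimal revenue of $h$ is at most $\max_{y\ge0}P(y)+1/k$, where
$$P(y)=(1-e^{-y})(1-\Omega^2ye^y)=1-e^{-y}-\Omega^2y(e^y-1).$$
The function $P$ is concave and $P'(\Omega)=0$. Hence
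$$\max_{y\ge0}P(y)=(1-\Omega)(1-\Omega^2)=0.2936\ldots\tag{14}$$
The ratio of the two revenues tends to $1/(1-\Omega)$. This proves the query lower bound in Theorem 1. ∎

### 5.3 Coverage rewards: NP-hardness

We use the following form of Feige's multi-prover theorem [8]; see [4] for this formulation.

> Fix an integer $t\ge2$ and $\delta>0$. There are finite alphabets $\Sigma,\Sigma'$ for which the following is NP-hard. Given a regular $t$-uniform hypergraph $(V,E)$ and maps $\pi_{e,v}:\Sigma\to\Sigma'$ for $v\in e$, distinguish these cases.
>
> **Yes:** some labeling $V\to\Sigma$ makes all $t$ projected labels agree on every edge.
>
> **No:** under every labeling, at most a fraction $\delta$ of the edges contain two vertices whose projected labels agree.

Take $t$ large and $\delta=t^{-5}$, and put $k=|V|$. Order the vertices within each edge. The universe is $E\times[t]^{\Sigma'}$, with the uniform probability measure.

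The agents are the pairs $(v,a)\in V\times\Sigma$, each of cost $\Omega^2/k^2$. Agent $(v,a)$ covers $(e,\xi)$ if, for some $j$, $v$ is the $j$-th vertex of $e$ and $\xi_{\pi_{e,v}(a)}=j$. Let $f(S)$ be the measure covered by $S$. By regularity, each agent covers measure $1/k$.

In the Yes case, the labeling gives $k$ agents who partition the universe. They yield revenue $1-\Omega^2$.

In the No case, let $g(S)>0$ and put $y=|S|/k$. By (3), $y<2$. Let $n_e$ count the agents of $S$ whose vertex lies in $e$. The average of $n_e$ over edges is $ty$.

Say that $e$ *clashes* if two of these agents, at distinct vertices, have the same projected label. Label each vertex uniformly at random from its labels in $S$, or arbitrarily if it has none. A clashing edge with $n_e\le t^2$ then has an agreeing pair with probability at least $t^{-4}$. So such edges form a fraction at most $1/t$ of all edges. By Markov's inequality, at most a fraction $2/t$ of the edges have $n_e>t^2$. In total, at most a fraction $3/t$ of the edges clash.

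On a non-clashing edge, each projected label $b$ in use belongs to a single position $j(b)$. There are $d_e\le n_e$ such labels, and the events $\xi_b=j(b)$ are independent, each of probability $1/t$. A point is covered exactly when some event occurs. It is covered by just one agent only if exactly one event occurs. By Le Cam's inequality, the number of events that occur is within total variation distance $d_e/t^2$ of a Poisson variable with mean $d_e/t$.

Let $u(x)=xe^{-x}$ for $x\le1$, and $u(x)=1/e$ for $x\ge1$. This function is concave, nondecreasing and at least $xe^{-x}$. The marginals in $S$ sum to the measure covered exactly once. Averaging over edges and applying Jensen's inequality,
$$f(S)\le1-e^{-y}+5/t,\qquad\sum_{i\in S}m_i(S)\le u(y)+5/t.$$

If $y\le1/4$, then $g(S)\le f(S)\le1/4$. For $1/4\le y<2$, inequality (2) gives
$$g(S)\le(1-e^{-y})\big(1-\Omega^2y^2/u(y)\big)+O(1/t).$$
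For $y\le1$ the main term is $P(y)$. For $y\ge1$ it is at most $1-e\Omega^2<0.13$. By (14),
$$\mathrm{OPT}\le(1-\Omega)(1-\Omega^2)+O(1/t).$$
This completes the proof of Theorem 1. ∎

### 5.4 XOS rewards: value and demand queries

Give every agent weight $w=s/(2k)$, that is, cost $w^2$. Put $V=1+s^2/2-6\eta$ and $K=\lceil4k/\eta\rceil$. Let $h(\emptyset)=0$, and define
$$h(S)=H(w|S|)\ \ (S\ne\emptyset),\qquad a(S)=\frac{V|S\cap A|}k,\qquad f_A=\max\{h,a\}.$$
Since $H$ is increasing and $H(x)/x$ is nonincreasing,
$$h(S)=\max_{B\ne\emptyset}h(B)\frac{|S\cap B|}{|B|}.$$
So $h$ and $f_A$ are XOS.

**Revenue of the hidden team.** By (9), $h(A)\le s^2/2+0.51<V(1-1/k)$ for large $k$. Hence $A$ has reward $V$ and marginals $V/k$ under $f_A$. Its revenue is $V-s^2/4=\rho-6\eta$.

**Revenue under $h$.** A singleton yields at most $H(w)\le1+sw$. By convexity, a larger team of weight $x$ has marginals at most $wH'(x)$. It therefore yields at most $H(x)(1-x/H'(x))$.

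By (8), this equals $1$ for $x\le x_1$. For $x\ge x_1$ it equals $sx-x^2$, which is at most $sx_1-x_1^2=1$ because $x_1>s/2$. So the optimal revenue of $h$ is at most $1+O(1/k)$.

**Value queries.** If $a(S)>h(S)$, then $|S\cap A|>k/V>\eta k$. Moreover $sw|S|<V$, so $|S|\le K$. By (13), this happens with probability at most $2^{-k}$.

**Demand queries.** Fix prices $q$. Let $C$ consist of the $K$ cheapest agents, and let $\bar q$ be the highest price in $C$. By (13), with probability at least $1-2^{-k}$ we have $|C\cap A|\le\eta k$. We claim that, in this event, every nonempty $S$ satisfies
$$a(S)-q(S)<\max_T\big(h(T)-q(T)\big).\tag{15}$$

If all prices exceed $V/k$, the left side is negative and (15) holds. Otherwise a singleton makes the right side at least $1-V/k>1-\eta$. There are then two cases.

- If $\bar q\ge(s-\eta)w$, every agent of $A\setminus C$ has price at least $(s-\eta)w$. So the left side is at most
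$$\eta V+V-(s-\eta)s/2=1-6\eta+\eta(V+s/2)<1-\eta.$$
- If $\bar q<(s-\eta)w$, then $h(C)-q(C)\ge\eta wK\ge2s>V$, while the left side is at most $V$.

This proves (15), which implies that $f_A$ and $h$ have the same demanded sets. Lemma 9 applies with $\beta=2^{-k}$, completing the proof of Theorem 2. ∎

## 6. Value queries beyond submodularity

We now prove Theorem 3.

**Algorithm.** Sort the agents by cost and split them into consecutive blocks of size $b=\lceil n^{1/3}\rceil$; the last block may be smaller. Peel every block and every singleton, and return the best team. Scale so that its revenue is $1$.

Let $S^*$ be optimal, with shares $\alpha_i$ summing to less than $1$. Subadditivity gives $c_i\le\alpha_if(\{i\})$. Hence
$$(1-\alpha_i)f(\{i\})\le f(\{i\})-c_i\le1.$$
Let $B$ be $S^*$ with an agent of largest share removed. Then $\mathrm{OPT}\le1+f(B)$. Every $i\in B$ has $\alpha_i\le1/2$, so $f(\{i\})\le2$ and $c_i\le2\alpha_i$. In particular, $c(B)\le2$.

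Call an agent *cheap* if $c_i\le b^{-2}$. At most $2b^2$ members of $B$ are not cheap. A block consisting of cheap agents has weight at most $1$, and hence value at most $3$ by (4). At most $b$ cheap agents lie outside such blocks. By subadditivity,
$$f(B)\le3\lceil n/b\rceil+2(b+2b^2)=O(n^{2/3}).$$

**Lower bound.** Put $k=\lceil(n^2\ln n)^{1/3}\rceil$ and give every agent cost $1/(2k)$. For a constant $C\ge6$, let $h(\emptyset)=0$ and
$$h(S)=C\big(\ln n+|S|k/n\big)\ \ (S\ne\emptyset),\qquad f_A(S)=\max\{h(S),|S\cap A|\}.$$
These functions are XOS, as in Section 5.4. For fixed $S$, the variable $|S\cap A|$ has mean $|S|k/n$. The Chernoff bound gives $\Pr[f_A(S)\ne h(S)]\le2^{-C\ln n}$. For any polynomial query bound, a large enough $C$ makes the probability in Lemma 9 at most $1/n$.

Since $h(A)=o(k)$, the team $A$ yields revenue $k/2$ under $f_A$. Under $h$, a team of size $j\ge2$ needs share $jn/(2Ck^2)$. Positive revenue thus requires $j<2Ck^2/n$. So the optimal revenue of $h$ is $O(\ln n+k^3/n^2)=O(\log n)$.

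Since $f_A=O(k)$, the algorithm's expected revenue is also $O(\log n)$. Its ratio is therefore at least of order $k/\log n$, which is of order $(n/\log n)^{2/3}$. ∎

## 7. Multiple projects

We now prove Theorem 4. Let there be $J$ projects, and let $(S_j^*)$ be an optimal allocation. A subscript $j$ refers to project $j$; we omit it when the project is fixed. Now $M$ denotes the best revenue of a single agent on a single project. We still have $M\le\mathrm{OPT}\le\sum_jU_j(S_j^*)\le nM$.

### 7.1 XOS rewards

Define $v(S)=U(S)$ if $|S|\le1$, and $v(S)=\frac34f(S)-w(S)^2$ otherwise. Then $R(S)\ge v(S)$ by (4). Put $\theta=32/77$ and $\eta=M/(400J)$.

**Lemma 10.** Given prices $q\ge0$, one can find in polynomial time a set $S$ with
$$v(S)-q(S)\ge\theta E-\eta,\qquad\text{where }E=\max_T\big(\tfrac34U(T)-q(T)\big).$$

*Proof.* For $\lambda>0$, let $\pi(y)=\lambda y$ for $y\le\lambda/2$, and $\pi(y)=y^2+\lambda^2/4$ otherwise. This function is convex with $\pi(0)=0$. So every set $T$ satisfies
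$$\lambda w(T)\le\sum_{i\in T}\pi(w_i)\le\pi(w(T))\le w(T)^2+\lambda^2/4.$$

Let $X$ be demanded at prices $\pi(w_i)+\frac43q_i$. Its value exceeds its price by at least $\frac43E-\lambda^2/4$. Also, every $Y\subseteq X$ has value at least its price, because $f(Y)\ge f(X)-f(X\setminus Y)$. One of three cases applies.

- If $w(X)\le3\lambda/4$, then $v(X)-q(X)\ge E-3\lambda^2/16$.
- If some $i\in X$ has $w_i\ge\lambda/6$, then $v(\{i\})-q_i\ge\pi(w_i)-w_i^2\ge5\lambda^2/36$.
- Otherwise some prefix $Y$ of $X$, in any order, has $|w(Y)-3\lambda/8|\le\lambda/12$. Then $v(Y)-q(Y)\ge\frac34\lambda w(Y)-w(Y)^2\ge77\lambda^2/576$.

In every case we obtain at least $\min\{E-3\lambda^2/16,\ 2\lambda^2/15\}$. At $\lambda^2=240E/77$ this equals $\theta E$. It suffices to try the empty set and all positive multiples of $\eta$ up to $4nM$ for $\lambda^2$. ∎

Consider the linear program
$$\max\sum_{j,S}y_{jS}v_j(S)\quad\text{s.t.}\quad\sum_Sy_{jS}\le1\ \ \forall j,\qquad\sum_j\sum_{S\ni i}y_{jS}\le\theta\ \ \forall i,\qquad y\ge0.$$
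Its dual minimizes $\sum_ju_j+\theta q(N)$ subject to $u,q\ge0$ and $u_j\ge v_j(S)-q(S)$.

Use Lemma 10 to look for a violated dual constraint. If it finds none, then
$$u_j\ge\theta\big(\tfrac34U_j(S_j^*)-q(S_j^*)\big)-\eta\qquad\text{for all }j.$$
The dual objective is then at least $\frac34\theta\,\mathrm{OPT}-J\eta$.

So for any smaller target $Z$, the ellipsoid method finds polynomially many constraints that rule out dual value at most $Z$. The primal restricted to the corresponding variables has value above $Z$. Trying multiples of $J\eta$ for $Z$, we obtain a solution $y$ of polynomial support and value at least $\frac34\theta\,\mathrm{OPT}-2J\eta$.

To round it, we use fair contention resolution, due to Feige and Vondrák [9]:

> Suppose players request an item independently, with probabilities $x_j$. There is an efficient rule that gives the item to at most one requester, such that each player receives it with probability $(1-\prod_j(1-x_j))/\sum_jx_j$, conditioned on requesting it.

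Each project independently requests a set $S$ with probability $y_{jS}$. Apply the rule to each agent. The success probability is at least $\beta=(1-e^{-\theta})/\theta$; discard agents at random to make it exactly $\beta$. Finally, peel the set that each project receives.

Suppose a project requests $S$ and receives $S'$. We claim that $\mathbb E[R(S')\mid S]\ge\beta v(S)$. This is immediate if $|S|\le1$. Otherwise choose an additive $a\le f$ with $a(S)=f(S)$. By (4),
$$R(S')\ge\tfrac34f(S')-w(S')^2\ge\sum_{i\in S'}\big(\tfrac34a_i-w_iw(S)\big),$$
and the right side has expectation $\beta v(S)$.

The expected total revenue is therefore at least
$$\tfrac34(1-e^{-\theta})\mathrm{OPT}-2J\eta\ge0.255\,\mathrm{OPT}-M/200\ge\mathrm{OPT}/4.\qquad∎$$

### 7.2 Submodular rewards

We return the better of two allocations. The first is a maximum-weight matching of agents to projects, with edge weights $f_j(\{i\})-c_{ij}$. Call its revenue $R_1\ge M$.

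The second comes from local search on the potential
$$\Phi=\sum_j\big(f_j(S_j)-2w_j(S_j)^2-2c_j(S_j)\big).$$
Start with empty teams. Unassign an agent whenever this does not decrease $\Phi$. Otherwise, move an agent, assigned or not, to a project whenever this increases $\Phi$ by more than $\varepsilon M/n$. Since $\Phi\le nM$, the search takes $O(n^2/\varepsilon)$ steps.

At the end, write $F_j=f_j(S_j)$ and $W_j=w_j(S_j)$. The marginal contribution of $i\in S_j$ to $\Phi$ is
$$q_i=m_i(S_j)-4w_{ij}W_j\ge0.$$
Thus every project pays total share at most $1/4$, and the revenue $R_2$ is at least $\frac34\sum_jF_j$.

Set $q_i=0$ for unassigned agents. By (1), $q(N)\le\sum_j(F_j-4W_j^2)$. For $i\notin S_j$, local optimality gives
$$f_j(S_j+i)-F_j\le4w_{ij}(W_j+w_{ij})+q_i+\varepsilon M/n.$$
Let $(B_j)$ be any disjoint sets. Sum this inequality over $i\in B_j\setminus S_j$ and over $j$. Submodularity and $4Wx-4W^2\le x^2$ then give
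$$\sum_j\big(U_j(B_j)-4c_j(B_j)\big)\le2\sum_jF_j+\varepsilon M.\tag{16}$$

To choose $B_j$, fix a project and let $X\subseteq S_j^*$ maximize $U$. If $X=\emptyset$, put $B_j=\emptyset$ and $e_j=0$. Otherwise let $i$ be a heaviest member of $X$, and put $B_j=X-i$ and $e_j=f(\{i\})-c_i$. Then
$$0\le U(X)-U(B_j)\le e_j-2w_iw(B_j),\qquad c(B_j)\le w_iw(B_j).$$
In either case,
$$U(B_j)-4c(B_j)\ge U(X)-2e_j\ge g(S_j^*)-2e_j.$$
The removed agents form a matching, so $\sum_je_j\le R_1$. By (16),
$$\mathrm{OPT}\le\tfrac83R_2+(2+\varepsilon)R_1\le\big(\tfrac{14}3+\varepsilon\big)\max\{R_1,R_2\}.\qquad∎$$

## 8. What remains open

We have not determined the exact multi-project thresholds. They lie in $[2.2277,\,4]$ for XOS rewards with demand queries, and in $[2.3102,\,14/3]$ for submodular rewards with value queries. The single-project threshold for submodular rewards with demand queries also remains open. Theorem 2 lowers its upper bound from $3.287$ to $\rho$.
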